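\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Hilb}{Hilb}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tcH}{\widetilde{\mathcal{H}}}
\newcommand{\opE}{\mathscr{E}}
\newcommand{\opK}{\mathrm{op}K}
\newcommand{\eu}{\mathrm{eu}}

\theoremstyle{plain}
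\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The McKay product for complex reflection groups]{Tensor products in the K-theoretical McKay correspondence for all complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For most complex reflection groups $W\subset GL(\kh)$, the quotient $(\kh\oplus\kh^*)/W$ has no crepant resolution. It always has a $\IQ$-factorial terminalization, whose vector bundles act on the representation ring of $W$ through Losev's form of the McKay correspondence. We compute this action for every $W$, equivariantly for the two-dimensional torus, and we determine the resulting ring over the integers. This extends Boissi\`ere's theorem on the Hilbert scheme of the plane. As an application, the conjecture of Bonnaf\'e and Rouquier on the equivariant cohomology of Calogero--Moser spaces holds modulo torsion for all groups and all parameters. Without removing the torsion it fails in type $B_7$.
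\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group of linear automorphisms of a symplectic vector space $V$, preserving the form. If $V/G$ has a projective crepant resolution $Y$, the McKay correspondence identifies $K(Y)$ with the representation ring $R(G)$, but only as a group. This leads to a question of Nakajima (see \cite{Bo} and \cite[Problem 1.5]{GK}).

\smallskip
\noindent\textbf{Ring structure problem.} Which operator on $R(G)$ corresponds to the tensor product by a vector bundle on $Y$, and which ring do these operators form?
\smallskip

For the symmetric group and $Y=\Hilb^n(\IC^2)$, Boissi\`ere \cite{Bo} expressed the operator of any linearized bundle through Macdonald polynomials, and found a closed formula for the tautological bundle. Koncki and Zielenkiewicz \cite{KZ} proved his conjecture on its Adams powers and computed the structure constants. For the groups $G(\ell,1,n)$, the theorem of Bezrukavnikov and Finkelberg \cite{BF} gives a similar description through wreath Macdonald polynomials; see \cite{OSW} for explicit eigenoperators. Apart from $G_4$, these are the only irreducible complex reflection groups for which $(\kh\oplus\kh^*)/W$ has a crepant resolution \cite{GK,Be1}.

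We remove the hypothesis that a resolution exists. Let $W\subset GL(\kh)$ be any finite complex reflection group, $V=\kh\oplus\kh^*$, and $Y\to V/W$ a $\IQ$-factorial terminalization. Losev \cite{Lo} constructed a \emph{Procesi sheaf} $P$ on $Y$ such that $\cH:=\mathcal{E}nd(P)$ is derived equivalent to $\IC[V]\rtimes W$. The torus $T=(\IC^*)^2$ acts on these objects, and one gets an isomorphism
$$
\Theta:\Lambda:=R(W)\otimes\IZ[q^{\pm1},t^{\pm1}]\longrightarrow K_T(\cH).
$$
It is the usual McKay isomorphism when $Y$ is smooth. For a $T$-linearized vector bundle $F$ on $Y$, define $\opE_F$ by
$$
F\otimes\Theta(f)=\Theta(\opE_F(f))\qquad\forall f\in\Lambda.
$$

An ample line bundle on $Y$ determines a class function $c$ on the reflections of $W$. The fixed points $y_\mu$ of $T$ are indexed by the \emph{Calogero--Moser families} $\mu\subset\Irr W$ for this parameter. The rational number $c_\chi:=\sum_s c(s)\chi(s)/\chi(1)$ takes a constant value $c_\mu$ for $\chi\in\mu$. Let $D_z$ be the class function $w\mapsto\det_\kh(1-zw)$. We define the \emph{Macdonald subspaces} of $\Lambda_\IK:=R(W)\otimes\IK$, where $\IK=\IQ(q,t)$, by
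\begin{align*}
N_\mu:={}&D_t\cdot\Span_\IK\{\chi\mid \chi\in\mu\text{ or }c_\chi>c_\mu\}\\
&\cap\ D_{1/q}\cdot\Span_\IK\{\chi\mid \chi\in\mu\text{ or }c_\chi<c_\mu\}.
\end{align*}
Denote by $F_\mu(q,t)$ the character of the fibre of $F$ at $y_\mu$.

\begin{theorem}\label{th:action}
One has $\Lambda_\IK=\bigoplus_\mu N_\mu$, and $\dim N_\mu$ is the number of characters in $\mu$. The operator $\opE_F$ acts on $N_\mu$ as multiplication by $F_\mu$.
\end{theorem}

For $W=S_n$ and $\kh=\IC^n$, the space $N_\mu$ is spanned by $\widetilde H_\mu[X(1-q)(1-t)]$, and the specialization $q=t=1$ is \cite[Theorem 1.1]{Bo}.

On a singular variety, the second half of the problem has an exact answer for the \emph{operational} K-theory ring $\opK_T(Y)$ of Anderson and Payne \cite{AP}. Vector bundles have classes in this ring, and it equals $K_T(Y)$ if $Y$ is smooth. Decompose the trivial character as $1=\sum_\mu\epsilon_\mu$ with $\epsilon_\mu\in N_\mu$.

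\begin{theorem}\label{th:ring}
The $\epsilon_\mu$ are non-zero. The McKay map $F\mapsto\Theta^{-1}(F\otimes P)$ extends to a ring isomorphism
$$
\opK_T(Y)\xrightarrow{\ \sim\ }\Lambda\cap\bigoplus_\mu\IK\,\epsilon_\mu,
$$
where the product on the right is defined by $\epsilon_\mu\odot\epsilon_\nu=\delta_{\mu,\nu}\epsilon_\mu$.
\end{theorem}

At $q=t=1$ there is a closed formula. Set $\age(w):=\dim\kh/\kh^w$ and $d(w):=\det(1-w\,|\,\kh/\kh^w)$, and write $F_\chi:=F_\mu$ for $\chi\in\mu$.

\begin{theorem}\label{th:closed}
For every $w\in W$ the limit
$$
\zeta_F(w):=\lim_{t\to1}\frac{1}{|W|\,(1-t)^{\age(w)}}\sum_{\chi\in\Irr W}F_\chi(t^{-1},t)\,\chi(1)\chi(w)
$$
exists. At $q=t=1$ one has, for $f\in R(W)$,
$$
(\opE_Ff)(w)=\sum_{\substack{w=w'w''\\ \age(w)=\age(w')+\age(w'')}}\zeta_F(w')\,\frac{d(w)}{d(w'')}\,f(w'').
$$
\end{theorem}

The same methods apply to the cohomology of the Calogero--Moser space $Z_c$, for an arbitrary complex parameter $c$. Let $B_c$ be the algebra of central elements of $\IC W$ whose eigenvalue on $\chi$ depends only on the family of $\chi$. It is the algebra of functions on the fixed points of $T_1:=\{qt=1\}\subset T$ in $Z_c$. Let $B_c^{\leq k}$ consist of its elements supported in age at most $k$. Bonnaf\'e and Rouquier \cite[Conjectures COH and ECOH]{BR} predicted that $Z_c$ has no odd cohomology, that $H^*(Z_c)$ is the associated graded algebra of $B_c$, and that $H^*_{T_1}(Z_c)$ is its Rees algebra. For smooth $Z_c$, this is due to Etingof--Ginzburg \cite{EG} and Bonnaf\'e--Shan \cite{BS}. We use complex coefficients and write $H^*_{T_1}(\mathrm{pt})=\IC[u]$.

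\begin{theorem}\label{th:cohomology}\text{}
\begin{enumerate}
\item For all $W$ and $c$, restriction to the fixed points is an isomorphism
$$
H^*_{T_1}(Z_c)/(\IC[u]\text{-torsion})\xrightarrow{\ \sim\ }\bigoplus_{k\geq0}u^kB_c^{\leq k}.
$$
\item For the Weyl group of type $B_7$ there is a parameter $c$ with $H^7(Z_c)\neq0$. Hence both conjectures are false as stated.
\end{enumerate}
\end{theorem}

The deformation of Verma modules in \S\ref{s:action} adapts the argument of \cite{BF} to singular varieties. Chern characters of Procesi summands were used in the smooth case in \cite{BS}; here we replace them by their non-derived pull-backs to a resolution. We do not treat symplectic groups that preserve no Lagrangian subspace, since the torus $T_1$ is then missing. Nor do we claim that vector bundles span $\opK_T(Y)$ when $Y$ is singular.

\section{Class functions}

\subsection{The ring of characters}\label{ss:characters}

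Set $n:=\dim\kh$, $R:=\IZ[q^{\pm1},t^{\pm1}]$ and $A:=\IC[V]\rtimes W$. The torus $T$ acts on $\IC[V]=\Sym(\kh^*\oplus\kh)$ with weight $q$ on $\kh^*$ and $t$ on $\kh$. The \emph{degree} of a $T_1$-eigenvector is the exponent of $q$ in its weight.

We identify $\Lambda$ with the Grothendieck group of $T$-equivariant $A$-modules of finite type, by $\chi\mapsto[\IC[V]\otimes\chi]$. A bar denotes the involution that inverts $q,t$ and dualizes characters. By the Koszul resolution, the trivial module $\IC$ has class $\Pi:=D_t\overline{D_{1/q}}$. The sesquilinear form
$$
\langle f,g\rangle:=\frac1{|W|}\sum_{w\in W}\frac{\bar f(w)\,g(w)}{\Pi(w)}
$$
on $\Lambda_\IK$ is non-degenerate, and remains so at $qt=1$. If $M$ is finite-dimensional, then $\langle[M'],[M]\rangle=\sum_i(-1)^i\Char\Ext^i_A(M',M)$. In particular,
\begin{equation}\label{eq:isotypic}
\langle\chi,[M]\rangle=\Char M_\chi,\qquad M_\chi:=\Hom_W(\chi,M).
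\end{equation}

\subsection{Calogero--Moser families} (\cite{BR,EG,Go1})\label{ss:families}

Let $\kc$ be the space of class functions on the reflections of $W$. For $c\in\kc$, the Cherednik algebra $H_c$ is the deformation of $A$ defined by
$$
[y,x]=\sum_s c(s)\,(x-s(x))(y)\,s\qquad(x\in\kh^*,\ y\in\kh).
$$
The spectrum $Z_c$ of its centre is finite over $\kh/W\times\kh^*/W$. It is a Poisson variety with an action of $T_1$. The \emph{Euler element} $\eu=\sum_ix_iy_i+\sum_sc(s)s$, written with dual bases, is central. We normalize the bracket by $\{f,\eu\}=\deg(f)f$.

For $\chi\in\Irr W$ consider the two Verma modules
$$
\Delta_c(\chi):=H_c\otimes_{\Sym(\kh)\rtimes W}\chi,\qquad
\Delta'_c(\chi):=H_c\otimes_{\Sym(\kh^*)\rtimes W}(\chi\otimes{\textstyle\bigwedge^n}\kh).
$$
Central elements of negative degree kill $\Delta_c(\chi)$, and those of degree zero act by scalars. So its support is a positively graded cone, whose vertex is a fixed point $\Omega_c(\chi)\in Z_c$. The Euler element takes the value $c_\chi$ there. The map $\Omega_c:\Irr W\to Z_c^{T_1}$ is onto, and its fibres are the \emph{families}.

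Likewise, the support of $\Delta'_c(\chi)$ is a negatively graded cone, and it has the same vertex. Indeed, the top degree of the coinvariant algebra of $\Sym(\kh^*)$ is $\bigwedge^n\kh$, so $\Delta'_c(\chi)$ maps non-trivially to a graded finite-dimensional quotient of $\Delta_c(\chi)$. For $c=0$, the Koszul resolutions give
\begin{equation}\label{eq:verma}
[\Delta_0(\chi)]=D_t\,\chi,\qquad[\Delta'_0(\chi)]=(-q)^nD_{1/q}\,\chi.
\end{equation}

\section{Terminalizations}

\subsection{Procesi sheaves} (\cite{Be2,BL,Ka,Lo,Na1,Na2})\label{ss:procesi}

A \emph{$\IQ$-factorial terminalization} is a projective crepant birational morphism $Y\to V/W$ with $Y$ normal, $\IQ$-factorial and terminal. Every projective crepant partial resolution is dominated by one \cite{BCHM}, so Theorem \ref{th:action} also covers the bundles on partial resolutions. We use the following results.

\begin{enumerate}
\item[(a)] (\cite[\S\S4--5]{Lo}) There is a reflexive sheaf $P$ on $Y$ with $\End(P)=A$ and $P^W=\cO_Y$, such that $\cH=\mathcal{E}nd(P)$ is maximal Cohen--Macaulay and has no higher cohomology. The functor $R\Gamma$ is an equivalence from the bounded derived category of coherent $\cH$-modules to that of $A$-modules of finite type. Its inverse is $\cH\otimes^L_A-$.

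\item[(b)] (\cite{Be2,Na1} and \cite[\S5]{Lo}) Let $\cY\to\Pic(Y)\otimes\IC$ be the universal graded Poisson deformation of $Y$. Each line bundle $L$ extends to a line bundle $\cL$ on $\cY$, and $\cH$ extends to a coherent algebra $\tcH$, flat over the base. There is a linear isomorphism $L\mapsto c(L)$ from the base to $\kc$, under which the global sections of $\tcH$ and $\cO_\cY$ are the family $(H_c)$ and its centre.

\item[(c)] (\cite{Na2}, \cite[Remark 4.8]{Lo}; see also \cite[\S2]{BL}) There are finitely many pairs $(Y,P)$. They define the same rational form $\kc_\IQ$ of $\kc$, and their nef cones cover it.

\item[(d)] (\cite{Ka,Na1}) The Kodaira--Spencer class of the Poisson family $\cY$ in the direction $c(L)$ is the first Chern class of $\cL$; this is the twistor property. In \v Cech terms, each nowhere vanishing local section $s$ of $\cL$ determines a vector field $\xi_s$ on its domain. It lifts the constant field $c(L)$, preserves the bracket, and satisfies
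$$
\xi_{fs}=\xi_s+f^{-1}\{f,-\}.
$$
\end{enumerate}

The map from $\cY$ to the total space of $(Z_c)$ is an isomorphism in codimension one, and $\tcH$ is reflexive. So all these objects are $T$-equivariant, and $\Theta$ is induced by $\cH\otimes^L_A-$. Note that $\Theta(1)=[P]$. After averaging, $\xi_s$ is $T_1$-invariant whenever $s$ is an eigenvector.

\subsection{Deformation to Calogero--Moser spaces}

\begin{lemma}\label{lem:deformation}
Let $L_1,\dots,L_r$ be nef line bundles on $Y$, and $Y\to X$ the contraction defined by $L=L_1\otimes\dots\otimes L_r$. Let $c=\sum_i\lambda_ic(L_i)$, where the $\lambda_i\in\IC$ are linearly independent over $\IQ$. The pull-back of $\cY$ by $\tau\mapsto\tau c$ has a contraction $\cX\to\IC$ with the following properties.
\begin{enumerate}
\item It is covered by $T_1$-stable affine open sets carrying invariant vector fields that lift $\partial/\partial\tau$.
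\item $\cX_0=X$, and $\cX_\tau=Z_{\tau c}$ for $\tau\neq0$.
\item Restriction from $\cX$ to any fibre is an isomorphism in cohomology, ordinary or $T_1$-equivariant.
\end{enumerate}
\end{lemma}

\begin{proof}
By the base point free theorem, we may replace the $L_i$ by powers and assume them globally generated. Nef bundles on $Y$ have no higher cohomology, by Kawamata--Viehweg vanishing. Hence their sections extend to $\cY$, and the contracting action of $\{q=t\}\subset T$ shows that the $\cL_i$ are globally generated. Over the line, set $\cX:=\Proj\bigoplus_kH^0(\cL^k)$. By the same vanishing, this construction commutes with passing to fibres.

For global eigensections $s_i$ of $\cL_i$, the field $\xi=\sum_i\lambda_i\xi_{s_i}$ lifts $\partial/\partial\tau$. It descends to the affine open set $\{s_1\cdots s_r\neq0\}$ of $\cX$. This gives (1).

Over $\tau\neq0$, the contracting action provides a global lift of $\partial/\partial\tau$. Subtract it from the fields $\xi$ and contract with the symplectic form. On the smooth locus of $\cY_{\tau c}$ we get local $1$-forms whose differences are $\pm\sum_i\lambda_i\,d\log(s_i/s_i')$. They extend to a resolution of singularities \cite{GKKP}. Therefore $\sum_i\lambda_i\deg(\cL_i|_C)=0$ for every complete curve $C\subset\cY_{\tau c}$. By independence of the $\lambda_i$, all these degrees vanish. So $\cL$ contracts every complete curve, which gives (2).

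By (1), the family $\cX$ is locally analytically trivial, so its constant sheaf has no vanishing cycles. The same holds for the direct image of this sheaf under the proper map from $\cX$ to its affinization. The affinization is a cone, the direct image is equivariant, and $\tau$ is homogeneous. Hence the stalk at the vertex is $H^*(\cX)=H^*(X)$, and the stalk of the nearby cycles is $H^*(\cX_1)$. This proves (3) for ordinary cohomology. The equivariant case follows from the Leray spectral sequence.
\end{proof}

In particular, $\cY_{c(L)}=Z_{c(L)}$ when $L$ is ample.

\subsection{Torus action} (compare \cite{BST})

\begin{lemma}\label{lem:fixed}
The fixed locus $\cY^{T_1}$ is a disjoint union of sections of $\cY\to\kc$. For $\chi\in\Irr W$, exactly one of them, $\sigma_\chi$, lies over $c\mapsto\Omega_c(\chi)$. Set $y_\chi:=\sigma_\chi(0)$ and let $L$ be ample and linearized. Then $\chi\mapsto y_\chi$ identifies the families for $c(L)$ with $Y^{T_1}=Y^T$. The fibre of $L$ at $y_\chi$ has degree $c(L)_\chi$, up to a constant independent of $\chi$.
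\end{lemma}

\begin{proof}
The fixed locus is proper over $\kc$. The invariant fields $\xi_s$ are tangent to it and lift a basis of $\kc$, so it is locally a product over $\kc$. The set of parameters with an infinite fibre is thus open and closed. It misses the ample classes, so it is empty. The fixed locus is therefore finite and \'etale over an affine space, hence a union of sections. By Borel's fixed point theorem, these sections cover the fixed loci of the $Z_c$. They have distinct images over an ample class. This proves everything except the last assertion.

Let $s$ be a local generator of $\cL$ near $y_\chi$, of degree $k$. The field $\xi_s$ preserves the bracket and commutes with $\{-,\eu\}$. Hence $\xi_s(\eu)$ is Poisson central, that is, a function on $\kc$. Restriction to $\sigma_\chi$ shows that it is the constant $c(L)_\chi$. Let $s'$ be a generator of degree $k'$ near $y_{\chi'}$, and $f=s/s'$. Then (d) gives
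$$
c(L)_\chi-c(L)_{\chi'}=f^{-1}\{f,\eu\}=k-k'.\qedhere
$$
\end{proof}

Since $\sum_\chi\chi(1)^2c_\chi=0$, the numbers $c(L)_\chi$ are rational.

\subsection{Localization}

We need the usual localization argument for modules over a sheaf of algebras.

\begin{lemma}\label{lem:localization}
Let $M$ be an equivariant coherent module over an equivariant coherent algebra, on a $T$-variety with an ample linearized line bundle $L$. In the Grothendieck group of modules supported on $\operatorname{Supp}M$, tensored with $\IK$, the class of $M$ is a combination of classes of modules on the fixed locus.
\end{lemma}

\begin{proof}
We use noetherian induction on the support. After filtering $M$, we may assume that it is a module on an invariant integral subscheme $Z$. If $T$ acts non-trivially on $Z$, some $L^k|_Z$ has non-zero eigensections with distinct weights $\lambda,\lambda'$. The classes $[M\otimes L^k]-\lambda[M]$ and $[M\otimes L^k]-\lambda'[M]$ come from smaller closed sets. So does $(\lambda-\lambda')[M]$.
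\end{proof}

Let $K_\mu\subset\Lambda_\IK$ be the span of the classes of the $\cH$-modules supported at $y_\mu$. By the lemma, the $K_\mu$ span $\Lambda_\IK$. They are mutually orthogonal by (a), and the form is non-degenerate. Hence
\begin{equation}\label{eq:decomposition}
\Lambda_\IK=\bigoplus_\mu K_\mu.
\end{equation}
The class of a complex has components only at the fixed points of its support.

\section{Action of linearized bundles}\label{s:action}

Fix an ample linearized line bundle $L$ and set $c:=c(L)$. The operator $\opE_F$ acts on $K_\mu$ by $F_\mu$, so the task is to compute $K_\mu$.

\begin{lemma}\label{lem:support}
If $y_\mu\neq y_\chi$ lies in the support of $\cH\otimes_A^L\Delta_0(\chi)$, then $c_\mu>c_\chi$. If it lies in the support of $\cH\otimes_A^L\Delta'_0(\chi)$, then $c_\mu<c_\chi$.
\end{lemma}

\begin{proof}
We prove the first statement. The second follows by exchanging $\kh$ and $\kh^*$, which reverses the degrees. Restrict $\cY$ and $\tcH$ to the line $\tau\mapsto\tau c$.

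Let $S\subset\cY$ be the zero set of the invariants in $\Sym(\kh)$ without constant term. We claim that all fibres $S_\tau$ have dimension at most $n$. For $\tau\neq0$, the fibre is finite over $\kh/W$. A point of $S_0$ lies over $\kh/W$, so by properness it has a limit under $T_1$. Take a chart around this limit as in Lemma \ref{lem:deformation}(1). Our point lies in the zero set of all functions of negative degree on the chart. This zero set is contained in $S$ and is preserved by the vector field, so its fibre over $0$ also has dimension at most $n$. The claim follows.

Right multiplication makes $\tcH$ a module over $\cO_\cY\otimes\Sym(\kh)$. By (a) and (b), it is Cohen--Macaulay of dimension $2n+1$. By the claim, a basis of $\kh$ together with $\tau$ cuts its support down to dimension at most $n$. These $n+1$ elements therefore form a regular sequence. Consequently
$$
M:=\tcH\otimes^L_{\Sym(\kh)\rtimes W}\chi
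$$
is a sheaf, flat over the line. Its fibre at $0$ is $\cH\otimes^L_A\Delta_0(\chi)$, and its other fibres are the modules $\Delta_{\tau c}(\chi)$. By flatness, its reduced support $\Sigma$ is the closure of the union of the $\Sigma_\tau$ for $\tau\neq0$.

Let $k_\mu$ and $k_\chi$ be the degrees of the fibres of $L$ at $y_\mu\in\Sigma$ and at $y_\chi$. For large $m$, there is an eigensection $s$ of $\cL^m$ that vanishes on $\sigma_\chi$ but not at $y_\mu$. It has degree $mk_\mu$, and it is non-zero on some $\Sigma_\tau$ with $\tau\neq0$. Now $\Sigma_\tau$ is a positively graded cone with vertex on $\sigma_\chi$. The sections of $\cL^m$ over it are generated in degree $mk_\chi$, and those vanishing at the vertex have strictly larger degree. Thus $k_\mu>k_\chi$, and Lemma \ref{lem:fixed} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:action}]
Let $U$ be a set of families such that $\mu\in U$ and $c_\nu>c_\mu$ imply $\nu\in U$. We also regard $U$ as a set of characters. Formula (\ref{eq:verma}) and Lemma \ref{lem:support} give
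\begin{equation}\label{eq:flags}
D_t\cdot\Span_\IK\{\chi\in U\}\subset\bigoplus_{\mu\in U}K_\mu,\qquad
D_{1/q}\cdot\Span_\IK\{\chi\notin U\}\subset\bigoplus_{\mu\notin U}K_\mu.
\end{equation}
The dimensions on the left add up to $\dim\Lambda_\IK$. By (\ref{eq:decomposition}), both inclusions are equalities.

Apply the first to $U=\{\mu\}\cup\{\nu\mid c_\nu>c_\mu\}$, and the second to the complement of $\{\mu\}\cup\{\nu\mid c_\nu<c_\mu\}$. Intersecting gives $N_\mu=K_\mu$. Removing $\mu$ from the first set gives the dimension of this space.
\end{proof}

\begin{remark}\label{rem:T1}
Lemma \ref{lem:localization} and this proof apply without change to $T_1$ in place of $T$. The Macdonald subspace is then $D_t\cdot\Span\{\chi\in\mu\}$.
\end{remark}

\section{The induced ring structure}

For a collection of scalars $a=(a_\mu)$, let $\opE_a$ be the operator acting on $N_\mu$ by $a_\mu$. Thus $\opE_a(1)=\sum_\mu a_\mu\epsilon_\mu$. The next lemma replaces the formula $\Theta(s_\lambda)=P_\lambda^*$ of the smooth case.

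\begin{lemma}\label{lem:inverse}
Let $g:Y'\to Y$ be an equivariant morphism from a smooth quasi-projective variety. Let $Q=g^*P$ be the ordinary pull-back, and $Q_\chi:=\Hom_W(\chi,Q)$. Assume that $\opE_a(1)=\sum_\chi r_\chi\chi$ with $r_\chi\in R$. Then $a_\mu\in R$, and the class
$$
\sum_\chi r_\chi[Q_\chi]^\vee\in K_T(Y')
$$
restricts to the constant $a_\mu$ on every component of the fixed locus lying over $y_\mu$. Moreover $\epsilon_\mu\neq0$. The same holds for $T_1$, also after extending scalars to $\IC[[u]]$ by $q=e^u$.
\end{lemma}

\begin{proof}
Let $M$ be an equivariant $\cH$-module supported at $y_\mu$. By orthogonality of the $K_\nu$, we have $\langle\opE_a(1),[M]\rangle=\bar a_\mu\langle1,[M]\rangle$. By (\ref{eq:isotypic}), this reads
\begin{equation}\label{eq:eigen}
\sum_\chi\bar r_\chi\Char M_\chi=\bar a_\mu\Char M^W.
\end{equation}
For the fibre $M=P(y_\mu)$ we have $\Char M^W=1$. This shows that $a_\mu\in R$, and that $\langle\epsilon_\mu,[M]\rangle=1$.

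Let $C$ be a fixed component over $y_\mu$. Each sheaf $\mathcal{T}or_i^{Y'}(Q,\cO_C)$ is an equivariant module over $\cO_C\otimes\cH(y_\mu)$. Filter it by the powers of the radical of the finite-dimensional algebra $\cH(y_\mu)$. The quotients are sums of terms $G\otimes M$, where $G$ is an equivariant sheaf on $C$ and $M$ is a simple equivariant $\cH(y_\mu)$-module. Applying (\ref{eq:eigen}) to each term gives
$$
\sum_\chi\bar r_\chi[Q_\chi]|_C=\bar a_\mu[Q^W]|_C=\bar a_\mu,
$$
because $Q^W=\cO_{Y'}$. It remains to dualize.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ring}]
A projective equivariant morphism is an \emph{envelope} if every invariant subvariety of its target is the birational image of an invariant subvariety of its source. By resolution of singularities, we can choose envelopes $g:Y'\to Y$ and $Y''\to Y'\times_YY'$ with smooth, possibly disconnected, sources. By \cite[\S\S4--5]{AP}, the ring $\opK_T(Y)$ is the equalizer of the two maps $K_T(Y')\to K_T(Y'')$.

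The varieties $Y'$ and $Y''$ are projective over the cone $V/W$. By the Bia\l ynicki-Birula decomposition, their equivariant K-groups inject into those of their fixed loci. Hence $\opK_T(Y)$ is the ring of all $a\in R^{Y^T}$ whose pull-back to $(Y')^T$ extends to a class $\alpha\in K_T(Y')$.

Consider the map $a\mapsto\opE_a(1)$. It is injective because $\epsilon_\mu\neq0$, and it is multiplicative for $\odot$. It extends the McKay map by Theorem \ref{th:action}. Its image contains $\Lambda\cap\bigoplus_\mu\IK\epsilon_\mu$ by Lemma \ref{lem:inverse}.

It remains to show that $\opE_a$ preserves $\Lambda$ when $a\in\opK_T(Y)$. The group $K_T(\cH)$ is spanned by the classes $[Rg_*M']$, where $M'$ is a coherent $g^*\cH$-module. Indeed, for a module on an invariant subvariety $Z$, pull it back to a subvariety of $Y'$ birational to $Z$. The direct image recovers the original class up to modules with smaller support, and we conclude by induction. Finally,
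$$
\opE_a[Rg_*M']=g_*(\alpha\cdot[M']),
$$
since Lemma \ref{lem:localization} reduces this identity to modules $M'$ on $(Y')^T$, for which it is clear. The right-hand side lies in $\Lambda$.
\end{proof}

\section{Filtration by the age}

From now on $qt=1$, except in \S\ref{s:tables}. For $a=(a_\mu)$, write $a_\chi:=a_\mu$ when $\chi\in\mu$, and set
$$
z_a:=\frac1{|W|}\sum_\chi a_\chi\,\chi(1)\,\chi.
$$
The central element with eigenvalues $a_\chi$ is $\sum_wz_a(w^{-1})w$. Convolution with $z_a$ multiplies the character $\chi$ by $a_\chi$. So Remark \ref{rem:T1} gives
\begin{equation}\label{eq:convolution}
(\opE_af)(w)=\sum_{w=w'w''}z_a(w')\,\frac{D_t(w)}{D_t(w'')}\,f(w'').
\end{equation}

\begin{lemma}\label{lem:regular}
The matrix of $\opE_a$ is regular at $t=1$ if and only if $z_a(w)$ vanishes there to order at least $\age(w)$, for all $w\in W$.
\end{lemma}

\begin{proof}
Near $t=1$ we have $D_t(w)\sim d(w)(1-t)^{n-\age(w)}$. Since $\age(w'w'')\leq\age(w')+\age(w'')$, the condition makes every term of (\ref{eq:convolution}) regular. For the converse, take for $f$ the character of the regular representation.
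\end{proof}

\begin{proof}[Proof of Theorem \ref{th:closed}]
The matrix of $\opE_F$ consists of Laurent polynomials, so the limits $\zeta_F(w)$ exist by Lemma \ref{lem:regular}. In (\ref{eq:convolution}), a term with $\age(w)<\age(w')+\age(w'')$ tends to zero. The remaining terms have the stated limits.
\end{proof}

\begin{remark}
For the tautological bundle on $\Hilb^n(\IC^2)$, the central element is $\sum_it^{-J_i}$, where the $J_i$ are the Jucys--Murphy elements. Thus $\zeta(1)=n$, $\zeta=1/k!$ on the cycles of length $k+1\geq2$, and $\zeta=0$ elsewhere. There are $(|I|-1)!\prod_{i\in I}\lambda_i$ cycles of length $|I|\geq2$ that join given cycles of lengths $\lambda_i$, $i\in I$. Theorem \ref{th:closed} becomes
$$
\opE(p_\lambda)=\sum_{I\neq\emptyset}|\lambda_I|\,p_{|\lambda_I|}\prod_{j\notin I}p_{\lambda_j},\qquad|\lambda_I|:=\sum_{i\in I}\lambda_i,
$$
which is the differential operator of \cite[Theorem 1.2]{Bo}.

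For any $W$ and $F$, passing to the Adams power $\psi^jF$ multiplies $\zeta_F(w)$ by $j^{\age(w)}$. So $\opE_{\psi^jF}=\sum_kj^k\opE_{F,k}$, where $\opE_{F,k}$ is the part raising the age by $k$. For the tautological bundle, this is the conjecture of Boissi\`ere proved in \cite{KZ}.
\end{remark}

\section{Cohomology of Calogero--Moser spaces}

\subsection{The ring modulo torsion}

\begin{proof}[Proof of Theorem \ref{th:cohomology}(1)]
Consider the smallest subspace of $\kc$ that contains $c$ and is defined over $\IQ$. By (c), for a suitable pair $(Y,P)$ it has a basis of nef classes $c(L_i)$. By minimality, the coordinates of $c$ in this basis are linearly independent over $\IQ$.

Lemma \ref{lem:deformation} now gives a contraction $Y\to X$ with $H^*_{T_1}(X)\cong H^*_{T_1}(Z_c)$. As in Lemma \ref{lem:fixed}, the fixed locus of $\cX$ is a disjoint union of sections, the images of the $\sigma_\chi$. So this isomorphism is compatible with restriction to the fixed points. By the localization theorem, the kernel of restriction is the torsion submodule.

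Let $a\in B_c$, viewed as a function on $X^{T_1}$ and, by pull-back, on $Y^{T_1}$. By Lemma \ref{lem:regular}, we must prove that $u^ka$ extends to a class on $X$ if and only if the matrix of $\opE_{u^ka}$ has entries in $\IC[[u]]$, where $q=e^u$.

Assume first that $u^ka$ extends to a class $\alpha$. Let $M$ be the complex on $Y$ that corresponds to the simple $A$-module $\psi\in\Irr W$, whose class is $\Pi\psi$. It is supported on the projective fibre $C$ of $Y$ over the origin. Choose a smooth envelope $h:C'\to C$. For $\chi\in\Irr W$, write $[M_\chi]=h_*\beta$ with $\beta\in K_{T_1}(C')$. Pull $\alpha$ back to $C'$. Formula (\ref{eq:isotypic}), localization and the Riemann--Roch theorem give
$$
\langle\chi,\opE_{u^ka}(\Pi\psi)\rangle=\int_{C'}\alpha\cdot\operatorname{ch}(\beta)\operatorname{td}(C')\in\IC[[u]].
$$
Indeed, both sides are the sum of the contributions of the points $y_\mu$ to the Euler characteristic of $M_\chi$, multiplied by $u^ka_\mu$. The bases $(\chi)$ and $(\Pi\psi)$ are dual, and the adjoint of $\opE_{u^ka}$ is $(-1)^k\opE_{u^ka}$. So the matrix is regular.

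Conversely, assume that the matrix is regular. Let $X_0\to Y$ be an equivariant projective resolution. Take the Chern character of the class given by Lemma \ref{lem:inverse}. Its component $\alpha_0\in H^{2k}_{T_1}(X_0)$ restricts to $u^ka$ on the fixed locus.

To descend it, extend $X_0\to X$ to a hypercovering by smooth $T$-varieties $X_p$, projective over $X$. Each $X_p$ is smooth and retracts onto a projective variety, so its cohomology is pure. Hence $H^*_{T_1}(X_p)$ is pure and free over $\IC[u]$, and it injects into the equivariant cohomology of the fixed locus. In particular, the two pull-backs of $\alpha_0$ to $X_1$ agree. The descent spectral sequence \cite{De}
$$
E_1^{p,j}=H^j_{T_1}(X_p)\Longrightarrow H^{p+j}_{T_1}(X)
$$
degenerates at $E_2$ for reasons of weight. Therefore $\alpha_0$ comes from $X$.
\end{proof}

\subsection{An odd cohomology class}

\begin{proof}[Proof of Theorem \ref{th:cohomology}(2)]
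Let $\{\pm1\}$ act on $\IC^2$ by scalars. Denote by $Y_{a,b}$ the variety of invariant ideals $I\subset\IC[x,y]$ such that the even and odd parts of $\IC[x,y]/I$ have dimensions $a$ and $b$. Set $m=a-(a-b)^2$. This quiver variety is empty if $m<0$. Otherwise it is a projective crepant resolution of $\IC^{2m}/W(B_m)$; see \cite{Go2,Ha}. We take
$$
Y:=Y_{8,7}\quad(m=7),\qquad Y^-:=Y_{8,6}\quad(m=4).
$$
Note that $Y_{8,b}$ is empty for $b\leq5$.

Let $\mathcal V_0$ and $\mathcal V_1$ be the even and odd tautological bundles. The line bundle $L=\det\mathcal V_0$ is nef. Its contraction $Y\to X$ is the Stein factorization of the map to $\Hilb^8(\IC^2/\pm1)$ that sends an ideal to its even part. In particular, $\mathcal V_0$ comes from $X$. By Lemma \ref{lem:deformation}, it suffices to show that $H^7(X)\neq0$; we then take $c=c(L)$.

For $I\in Y$, let $J$ be the largest invariant ideal with the same even part. Either $J=I$, and the fibre through $I$ is a point, or $J\in Y^-$. In the second case, the fibre is the space of hyperplanes in the odd part of $J/(x,y)J$. For any $J\in Y^-$, the socle of $\IC[x,y]/J$ has no odd part, because $Y_{8,5}$ is empty. The Koszul complex then shows that the odd part of $J/(x,y)J$ has dimension $2\cdot8-2\cdot6=4$.

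Hence $Y$ contains a $\mathbb P^3$-bundle $E\to Y^-$, and $X$ is obtained topologically by collapsing its fibres. This gives an exact sequence
\begin{equation}\label{eq:MV}
H^5(E)\to H^6(X)\to H^6(Y)\oplus H^6(Y^-)\to H^6(E)\to H^7(X).
\end{equation}

By \cite{GK}, $Y$ and $Y^-$ have no odd cohomology, and their Betti numbers $b_{2k}$ count the conjugacy classes of age $k$. The classes of $W(B_m)$ are the pairs of partitions $(\lambda,\nu)$ of total weight $m$, with age $m-l(\lambda)$. We find
$$
(b_0,b_2,b_4,b_6)(Y^-)=(1,2,5,7),\qquad b_6(Y)=10.
$$
Thus $H^5(E)=0$ and $b_6(E)=1+2+5+7=15$.

By Kirwan surjectivity \cite{MN}, the space $H^6(Y)$ is spanned by the ten monomials of weight three in the Chern classes of $\mathcal V_0$ and $\mathcal V_1$. These monomials are therefore independent. Three of them involve only $\mathcal V_0$, so $b_6(X)\geq3$. The sequence (\ref{eq:MV}) gives
$$
b_7(X)\geq15-(10+7-3)=1.
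$$
Finally, if $H^*_{T_1}(Z_c)$ were the Rees algebra, it would be even and free over $\IC[u]$. This would force $H^7(Z_c)=0$.
\end{proof}

This parameter is not generic. We do not know whether odd cohomology can occur for generic $c$.

\section{Numerical tables}\label{s:tables}

Let $W$ be the dihedral group of order $2m$, with $m\geq3$ odd, and take $c>0$. There is no crepant resolution when $m\geq5$. The three families are $\{1\}$, the set of two-dimensional characters, and $\{\det\}$ \cite{Bon}. We label them $+,0,-$.

We have $N_+=\IK D_t$. By (\ref{eq:flags}), the element $(1-\epsilon_+)/D_{1/q}$ does not involve the trivial character. Solomon's formula for invariant differential forms then gives $\epsilon_+$, and $\epsilon_-$ is obtained by exchanging $q$ and $t$:
$$
\epsilon_+=\frac{1-t\kh+t^2\det}{(1-tq^{-1})(1-tq^{1-m})},\qquad
\epsilon_-=\frac{1-q\kh+q^2\det}{(1-qt^{-1})(1-qt^{1-m})}.
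$$
By Theorem \ref{th:ring}, the ring $\opK_T(Y)$ is the free $R$-module with basis $1,\kh,\det$. Its product is determined by the coordinates
$$
\begin{array}{|c||c|c|c|}
\hline
 &\epsilon_+&\epsilon_0&\epsilon_-\\
\hline\hline
1&1&1&1\\
\hline
\kh&q^{-1}+q^{1-m}&q^{-1}+t^{-1}&t^{-1}+t^{1-m}\\
\hline
\det&q^{-m}&(qt)^{-1}&t^{-m}\\
\hline
\end{array}
$$
At $q=t=1$ the multiplication table is
$$
\begin{array}{|c||c|c|}
\hline
\odot&\kh&\det\\
\hline\hline
\kh&m-4+(4-m)\kh+m\det&m-2+(1-m)\kh+(m+2)\det\\
\hline
\det&m-2+(1-m)\kh+(m+2)\det&m-1-m\kh+(m+2)\det\\
\hline
\end{array}
$$
For $m=3$ this agrees with the table for $S_3$ in \cite{Bo}.

\begin{thebibliography}{BCHM}

\bibitem[AP]{AP} D. Anderson and S. Payne, \emph{Operational K-theory}, Doc. Math. \textbf{20} (2015).

\bibitem[Be1]{Be1} G. Bellamy, \emph{On singular Calogero--Moser spaces}, Bull. Lond. Math. Soc. \textbf{41} (2009).

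\bibitem[Be2]{Be2} G. Bellamy, \emph{Counting resolutions of symplectic quotient singularities}, Compos. Math. \textbf{152} (2016).

\bibitem[BST]{BST} G. Bellamy, T. Schedler and U. Thiel, \emph{Hyperplane arrangements associated to symplectic quotient singularities}, Banach Center Publ. \textbf{116} (2018).

\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Wreath Macdonald polynomials and the categorical McKay correspondence}, Camb. J. Math. \textbf{2} (2014).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Bo]{Bo} S. Boissi\`ere, \emph{Towards the multiplicative behavior of the K-theoretical McKay correspondence}, arXiv:math/0501407.

\bibitem[BL]{BL} P. Boixeda Alvarez and I. Losev, \emph{Affine Springer fibers, Procesi bundles, and Cherednik algebras}, arXiv:2104.09543.

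\bibitem[Bon]{Bon} C. Bonnaf\'e, \emph{On the Calogero--Moser space associated with dihedral groups}, Ann. Math. Blaise Pascal \textbf{25} (2018).

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, \emph{Cherednik algebras and Calogero--Moser cells}, arXiv:1708.09764, version of March 2022.

\bibitem[BS]{BS} C. Bonnaf\'e and P. Shan, \emph{On the cohomology of Calogero--Moser spaces}, Int. Math. Res. Not. (2020).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem[EG]{EG} P. Etingof and V. Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. \textbf{147} (2002).

\bibitem[GK]{GK} V. Ginzburg and D. Kaledin, \emph{Poisson deformations of symplectic quotient singularities}, Adv. Math. \textbf{186} (2004).

\bibitem[Go1]{Go1} I. Gordon, \emph{Baby Verma modules for rational Cherednik algebras}, Bull. Lond. Math. Soc. \textbf{35} (2003).

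\bibitem[Go2]{Go2} I. Gordon, \emph{Quiver varieties, category $\cO$ for rational Cherednik algebras, and Hecke algebras}, Int. Math. Res. Pap. (2008).

\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs and T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011).

\bibitem[Ha]{Ha} M. Haiman, \emph{Combinatorics, symmetric functions, and Hilbert schemes}, Current Developments in Mathematics 2002, International Press.

\bibitem[Ka]{Ka} D. Kaledin, \emph{On the coordinate ring of a projective Poisson scheme}, Math. Res. Lett. \textbf{13} (2006).

\bibitem[KZ]{KZ} J. Koncki and M. Zielenkiewicz, \emph{The multiplicative structure of the K-theoretical McKay correspondence for the Hilbert scheme of points in the complex plane}, arXiv:2407.14293.

\bibitem[Lo]{Lo} I. Losev, \emph{Derived equivalences for symplectic reflection algebras}, Int. Math. Res. Not. (2021).

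\bibitem[MN]{MN} K. McGerty and T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. \textbf{212} (2018).

\bibitem[Na1]{Na1} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008).

\bibitem[Na2]{Na2} Y. Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015).

\bibitem[OSW]{OSW} D. Orr, M. Shimozono and J. J. Wen, \emph{Wreath Macdonald operators}, arXiv:2211.03851.

\end{thebibliography}

\end{document}
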